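\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathbb D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{Partition function of planar and isoradial dimer models\\ without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}
\begin{abstract}
De Tili\`ere proved that the free energy of a periodic isoradial dimer model is given by Kenyon's local formula. We show that this formula is the equality case of an inequality which holds for every finite bipartite graph in the plane or on the torus, with arbitrary positive weights: $\log Z$ is at least the maximum of an explicit sum of Lobachevsky functions over fractional matchings. On isoradial graphs with rhombus angles bounded away from $0$ and $\pi/2$, we prove that the inequality is asymptotically an equality, with no periodicity and for every boundary condition. As an example, we find the optimal exponential lower bound for the number of perfect matchings of planar cubic bipartite graphs.
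\end{abstract}

\section{Introduction}

The main theorem of \cite{dT}, conjectured in \cite{Ken}, computes the growth rate of the toroidal partition function of a periodic isoradial dimer model as a sum over edges. In this paper we extend it in three ways. The sum is a lower bound for every planar or toroidal bipartite dimer model, already at finite size. Among periodic models, equality characterizes isoradiality. Finally, for isoradial models neither periodicity nor the torus is needed: the same local expression, maximized over the angles, gives the leading order of $\log Z$ on any large domain. We begin with the definitions.

\subsection{Dimer model}

All graphs are bipartite, with white and black vertices. A finite graph is {\bf toroidal} if it is embedded in the torus and its faces are discs. Given positive weights $\nu$ on the edges of a finite graph $G$, the {\bf partition function} is
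\[
Z(G,\nu)=\sum_M\nu(M),\qquad \nu(M)=\prod_{e\in M}\nu(e),
\]
where $M$ runs over the perfect matchings of $G$. We always assume that there is one. Two weight functions are {\bf gauge equivalent} if their ratio on each edge $wb$ is $g(w)g(b)$, for some positive function $g$ on vertices. If $G$ is an infinite planar graph, periodic with its coloring under a lattice $\Lambda$, we write $G_n=G/n\Lambda$. For periodic weights, $n^{-2}\log Z(G_n,\nu)$ converges \cite[Theorem 3.5]{KOS}.

\subsection{Fractional matchings}

A {\bf fractional matching} is a function $p\geq0$ on edges which sums to $1$ around every vertex. Perfect matchings are identified with their indicator functions. Let $L(t)=-\int_0^t\log(2\sin s)\,ds$ be Lobachevsky's function. It satisfies $L(0)=L(\pi)=0$ and $L(\pi-t)=-L(t)$. For finite $G$, set
\[
\Phi(p)=\sum_e\Bigl(p(e)\log\nu(e)+\frac1\pi L(\pi p(e))\Bigr),\qquad
\Phi^*(G,\nu)=\max_p\Phi(p).
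\]
A gauge transformation adds the same constant to $\Phi$ and to $\log Z$.

\subsection{Isoradial dimer models}

A graph embedded in the plane is {\bf isoradial} if each face is inscribed in a unit circle and contains its center. An edge $e$ and the centers of the two adjacent faces span a rhombus, whose angle at the endpoints of $e$ is denoted by $2\theta_e$. The {\bf critical weight function} is $\nu(e)=2\sin\theta_e$. The {\bf rhombus angles} $\theta_e$ sum to $\pi$ around each vertex, so $\theta/\pi$ is a fractional matching.

For $\eta>0$, let $\G_\eta$ be the set of bipartite isoradial graphs whose rhombi tile the plane and satisfy $\eta\leq\theta_e\leq\pi/2-\eta$. It contains every periodic isoradial graph with non-degenerate rhombi, for $\eta$ small enough. For a finite subgraph or toroidal quotient $A$, put
\[
\Psi(A)=\sum_{e\in A}\Bigl(\frac{\theta_e}{\pi}\log 2\sin\theta_e+\frac1\pi L(\theta_e)\Bigr).
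\]
The theorem of \cite{dT} states that for periodic isoradial $G$ with critical weights,
\begin{equation}\label{old}
\lim_{n\to\infty}n^{-2}\log Z(G_n,\nu)=\Psi(G_1).
\end{equation}

\subsection{Results}

The first theorem makes no assumption on the geometry or the weights.

\begin{thm}\label{T1}
For every finite planar or toroidal bipartite graph $G$ and all positive weights $\nu$,
\[
\log Z(G,\nu)\geq\Phi^*(G,\nu).
\]
\end{thm}

The second one shows that (\ref{old}) characterizes isoradial models.

\begin{thm}\label{T2}
Let $G$ be a periodic planar bipartite graph whose faces are bounded by simple cycles, with periodic positive weights $\nu$. Let $\theta$ be any periodic function on edges, with values in $(0,\pi/2)$, which sums to $\pi$ around every vertex. Then
\[
\lim_{n\to\infty}\frac1{n^2}\log Z(G_n,\nu)\geq
\sum_{e\in G_1}\Bigl(\frac{\theta_e}{\pi}\log\nu(e)+\frac1\pi L(\theta_e)\Bigr).
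\]
Equality holds if and only if the $\theta_e$ are the rhombus angles of a periodic isoradial embedding of $G$, and $\nu$ is gauge equivalent on $G_1$ to $2\sin\theta$.
\end{thm}

The third one treats all domains of all graphs of $\G_\eta$. If $A$ is an induced subgraph, $|A|$ is its number of vertices, and $\partial A$ is the set of its vertices having a neighbor outside $A$.

\begin{thm}\label{T3}
For all $\eta,\varepsilon>0$ there is a constant $C$ such that, for every $G\in\G_\eta$ with critical weights $\nu$, and every finite induced subgraph $A$ having a perfect matching,
\[
\Phi^*(A,\nu)\leq\log Z(A,\nu)\leq\Phi^*(A,\nu)+\varepsilon|A|+C|\partial A|.
\]
\end{thm}

This determines the exhaustions along which Kenyon's formula holds.

\begin{cor}\label{C4}
Fix $\eta$. Let $A_n$ be finite induced subgraphs of graphs of $\G_\eta$, having perfect matchings, with $|\partial A_n|=o(|A_n|)$.
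\begin{enumerate}
\item One has $\log Z(A_n,\nu)\leq\Psi(A_n)+o(|A_n|)$.
\item One has $\log Z(A_n,\nu)=\Psi(A_n)+o(|A_n|)$ if and only if the $A_n$ have fractional matchings $p_n$ with $\sum_e|p_n(e)-\theta_e/\pi|=o(|A_n|)$. Every $G\in\G_\eta$ has such an exhaustion.
\item If $T_n$ are toroidal quotients of graphs of $\G_\eta$, and the shortest period of $T_n$ tends to infinity, then $\Psi(T_n)\leq\log Z(T_n,\nu)\leq\Psi(T_n)+o(|T_n|)$.
\end{enumerate}
\end{cor}

\begin{itemize}
\item Formula (\ref{old}) is the case $T_n=G_n$ of the last item. Our proofs do not use it.
\item The extensions of (\ref{old}) known to us keep a periodic graph. They include the finite-size corrections of \cite{KSW}, the local formulas in higher genus of \cite{BCdT}, and the treatment of quasi-periodic weights, in a regularized sense, in \cite{BBS}. The variational principles of \cite{CKP,Kuc} also concern periodic graphs. Kenyon \cite{Ken} remarked that his formula should make sense for uniquely ergodic graphs, and it is extended formally to non-periodic graphs in \cite{DS}. Theorem \ref{T3} assumes no ergodicity, no scaling limit of the domains and no simple connectivity.
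\item Theorem \ref{T1} is a planar counterpart of the inequality of Schrijver and Gurvits \cite{Sch,Gur}, which holds for all bipartite graphs with $(1-p)\log(1-p)-p\log p$ in place of $L(\pi p)/\pi$. An extremal property of isoradial models, among Harnack curves with given boundary data, was found in \cite{KO}. A lower bound of similar shape for periodic spanning trees was conjectured in \cite{CKL}, with angles that need not form a fractional matching, and was disproved in \cite{CK}.
\item A boundary term is needed in Theorem \ref{T3}, as one sees by taking for $A$ many distant faces. We do not know whether the term $\varepsilon|A|$ or the bound on the angles can be removed, and our constant $C$ is not effective.
\end{itemize}

\subsection{Example: cubic graphs}

A cubic bipartite graph with $2n$ vertices has at least $(4/3)^n$ perfect matchings \cite{Voo}, and the base $4/3$ is optimal \cite{Sch}. If the graph is planar or toroidal, Theorem \ref{T1} with $\nu\equiv1$ and $p\equiv1/3$ gives at least
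\[
\exp\Bigl(\frac{3n}{\pi}L\Bigl(\frac\pi3\Bigr)\Bigr)=(1.3813\ldots)^n
\]
perfect matchings. This base is optimal for planar graphs. Indeed, divide each face of an octahedron into $k^2$ triangles and take the dual graph. Removing $O(k)$ edges cuts it into eight pieces of the honeycomb lattice, to which the first item of Corollary \ref{C4} applies.

\section{Proof of Theorems \ref{T1} and \ref{T2}}

The power $Z^N$ is a sum over $N$-tuples of perfect matchings. We multiply each term by a complex number of modulus one, which can only decrease the modulus of the sum, and find that the new sum is explicit. Section \ref{S21} defines these phases, Section \ref{S22} computes the sum, and Section \ref{S23} lets $N$ tend to infinity.

Replacing an edge $e$ by a path of three edges, with weights $\nu(e),1,1$ and values $p(e),1-p(e),p(e)$, changes none of the quantities below. We may thus assume that finite planar graphs are simple, and drawn with straight edges and with vertices at distinct heights.

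\subsection{Curvature and twist}\label{S21}

If the boundary of a face $x$ has $2k$ edges, counted with multiplicity, the {\bf curvature} of a fractional matching $p$ at $x$ is
\[
\kappa_p(x)=\sum_{e\in\partial x}p(e)-k+1.
\]

\begin{lem}\label{euler}
Let $M$ be a perfect matching of a connected plane graph. The sum of $\kappa_M$ over the faces inside an $M$-alternating cycle is $1$. In particular, if $\kappa_M\equiv0$ then $M$ has no alternating cycle.
\end{lem}
\begin{proof}
Let the cycle have length $2\ell$ and enclose $n_0$ vertices, $n_1$ edges and $n_2$ faces. The enclosed vertices are matched to each other, so the sum is $(n_0+\ell)-(n_1+\ell)+n_2$. This is $1$ by Euler's formula.
\end{proof}

Let $M,M'$ be perfect matchings of a finite connected plane graph. Orient $M$ from black to white and $M'$ from white to black, and discard common edges. The {\bf twist} $t(M,M')=-t(M',M)$ is the number of counterclockwise cycles obtained, minus the number of clockwise ones. If $g(x)$ is the total winding number of the cycles around $x$, Lemma \ref{euler} gives $t(M,M')=\sum_xg(x)\kappa_{M'}(x)$.

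Suppose that $x$ is a bounded face and $\partial x$ is a simple cycle. Then $\kappa_M(x)\leq1$, with equality exactly when $\partial x$ is $M$-alternating. In that case one can {\bf flip} $M$ at $x$, that is, pass to the other perfect matching of $\partial x$. This changes $g$ at $x$ only, so
\begin{equation}\label{flip}
\text{flipping $M$ at $x$ changes $t(M,M')$ by }\pm\kappa_{M'}(x),
\end{equation}
where the sign depends only on the direction of the flip.

\subsection{A product formula}\label{S22}

Fix $N\geq1$ and put
\[
q=e^{i\pi/(N+1)},\qquad[j]=\frac{q^j-q^{-j}}{q-q^{-1}},\qquad[j]!=[1]\cdots[j],\qquad
\qb{j}{r}=\frac{[j]!}{[r]!\,[j-r]!}.
\]
Then $[0]=[N+1]=0$, and $[j]=[N+1-j]>0$ for $1\leq j\leq N$. Hence $\qb Nr=1$ for $0\leq r\leq N$.

\begin{lem}\label{product}
Let $G$ be a finite connected plane bipartite graph with white vertex set $W$. Let $m$ be a non-negative integer function on edges which sums to $N$ around every vertex. Then
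\begin{equation}\label{moy}
\sum_{M_1+\dots+M_N=m}q^{\sum_{c<d}t(M_c,M_d)}=\frac{([N]!)^{|W|}}{\prod_e[m(e)]!}.
\end{equation}
\end{lem}

The left side is the state sum of Murakami, Ohtsuki and Yamada \cite{MOY}, studied for dimers in \cite{DKOPT}. Its factorization reflects the known degeneration of $U_q(\mathfrak{sl}_N)$ at level one. We give a direct proof, using the ladder description of webs of \cite{CKM}.

\begin{proof}
{\em Step 1: encoding.} Call $1,\dots,N$ colors, and set $T(e)=\{c:e\in M_c\}$. The tuples in (\ref{moy}) correspond to the families of sets $T(e)$ of size $m(e)$ which partition the colors around every vertex.

Consider a long row of $2l$ sites, each holding a set of colors. Initially the $l$ leftmost sites are full and the others are empty. A {\em transfer} moves some colors from a site to an adjacent site holding none of them. Sweep $G$ upwards by a horizontal line. The edges meeting the line are assigned sites, in the same left to right order. The site of $e$ holds $T(e)$ if the black end of $e$ is below the line, and the complement of $T(e)$ otherwise. All other sites are full or empty, and are called spare. A spare site can be exchanged with a neighbor by a transfer involving no choice, so spare sites can be moved wherever they are needed.

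To pass a black vertex, take a spare full site and let it give $T(e)$ to each incident edge $e$ in turn, lower edges first. The site of a lower edge is thereby filled, and becomes spare. An upper edge receives its colors in a spare empty site. To pass a white vertex, let a spare empty site collect the sets $T(e)$ in the same way: it empties the sites of the lower edges, then draws on one spare full site for each upper edge. At the end, move the full sites back to the left.

The positions, directions and sizes of all these transfers depend only on $m$. The ways of performing them are in bijection with the tuples in (\ref{moy}).

{\em Step 2: a first representation.} Take the vector space whose basis is the set of states of the row, graded by the sizes $k=(k_1,\dots,k_{2l})$ of the sets. Let $h_i(c)$ be $1$ if color $c$ is present at site $i$ and absent at $i+1$, $-1$ in the opposite case, and $0$ otherwise. Let $e_i^c$ move $c$ from site $i+1$ to $i$, and let $f_i^c$ move it from $i$ to $i+1$; an impossible move gives zero. Define
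\[
E_i=\sum_cq^{\frac12\left(\sum_{d>c}h_i(d)-\sum_{d<c}h_i(d)\right)}e_i^c,
\]
and $F_i$ by the same formula with $f_i^c$. On vectors of degree $k$,
\begin{equation}\label{comm}
E_iF_j-F_jE_i=\delta_{ij}\,[k_i-k_{i+1}].
\end{equation}
Indeed, this is immediate for a single color. Our operators are obtained from that case by the usual coproduct $X\mapsto X\otimes q^{h_i/2}+q^{-h_i/2}\otimes X$, for $X=E_i,F_i$, which preserves (\ref{comm}).

To a transfer of size $r$ associate $E_i^r/[r]!$ or $F_i^r/[r]!$, and let $U$ be the product of these operators along the sweep. The initial state $v$ spans its graded component, so $Uv=\lambda v$ for a scalar $\lambda$. We claim that $\lambda$ is the left side of (\ref{moy}).

In a transfer of $r$ given colors, the pairs of moved colors contribute $[r]!$ after summation over the $r!$ orders, and this cancels the denominator. A pair $c<d$ contributes $h_i(d)/2$ to the exponent of $q$ if only $c$ is moved, and $-h_i(c)/2$ if only $d$ is moved. Now the sites holding $c$ but not $d$ follow the upward strands of the cycles defining $t(M_c,M_d)$, and those holding $d$ but not $c$ follow the downward strands. The contribution is non-zero exactly when two strands are created or destroyed, that is, at a local extremum of a cycle. It is then $1/2$ if the upward strand is on the right, and $-1/2$ otherwise. The total for a cycle is its rotation number $\pm1$, which proves the claim.

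{\em Step 3: a second representation.} The scalar $\lambda$ is determined by (\ref{comm}) and the relations $E_iv=0$. Indeed, these rewrite $Uv$ as a combination of words in the $F_j$ applied to $v$, and only the empty word has the degree of $v$.

Consider the space with one basis vector $v_k$ for each $k\in\{0,\dots,N\}^{2l}$, and set
\[
E_iv_k=\sqrt{[k_i+1][k_{i+1}]}\;v_{(\dots,k_i+1,k_{i+1}-1,\dots)},\qquad F_i=E_i^{\mathsf T}.
\]
This makes sense because $[0]=[N+1]=0$. Relation (\ref{comm}) is clear for $i\neq j$, and for $i=j$ it reads $[a][b+1]-[a+1][b]=[a-b]$. The $E_i$ kill $v_{(N,\dots,N,0,\dots,0)}$. We may therefore compute $\lambda$ in this space.

Here a transfer of size $r$, from a site of size $a$ to a site of size $b$, contributes $\bigl(\qb ar\qb{b+r}r\bigr)^{1/2}$. Since $\qb rr=\qb Nr=1$, exchanges with spare sites contribute $1$. For the same reason, in the passage of a vertex only the binomials of the giving or collecting site remain. They multiply to $\bigl([N]!/\prod_e[m(e)]!\bigr)^{1/2}$, the product being over incident edges. The product over all vertices is the right side of (\ref{moy}).
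\end{proof}

\subsection{Proof}\label{S23}

Theorem \ref{T1} is the case $\F=\emptyset$ of the following proposition. For a face $x$ bounded by a simple cycle, let $Y_x$ be the ratio of the weights of the two perfect matchings of $\partial x$.

\begin{prop}\label{curv}
Let $G$ be finite, planar or toroidal, and let $p$ be a fractional matching. Let $\F$ be a set of faces (bounded ones, in the planar case) with $\kappa_p>0$, whose boundaries are vertex-disjoint simple cycles. Then
\begin{equation}\label{strong}
\log Z(G,\nu)\geq\Phi(p)+\frac23\sum_{x\in\F}\frac{Y_x}{(1+Y_x)^2}\,\kappa_p(x)^3.
\end{equation}
\end{prop}

\begin{proof}
{\em Planar case.} We may assume that $G$ is connected and, by continuity, that $p$ is rational. Take $N$ such that $Np$ is integral, and put $D_x=N\kappa_p(x)$. Let
\[
S=\sum q^{\sum_{c<d}t(M_c,M_d)}\,\nu(M_1)\cdots\nu(M_N),
\]
summed over the tuples with $\sum_c\kappa_{M_c}(x)=D_x$ for all $x\in\F$. This condition depends only on $m=\sum_cM_c$. By Lemma \ref{product} each $m$ contributes a positive amount. Keeping only $m=Np$,
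\[
S\geq([N]!)^{|W|}\prod_e\frac{\nu(e)^{Np(e)}}{[Np(e)]!}.
\]
Since $\sum_ep(e)=|W|$, each $[j]$ may be replaced here by $2\sin\frac{\pi j}{N+1}$. Riemann sums then give
\begin{equation}\label{Slow}
\log S\geq N\Phi(p)-o(N).
\end{equation}

We now bound $S$ from above. Flips at faces of $\F$ commute, and change none of the numbers $\kappa_{M_c}(x)$, $x\in\F$. Group the tuples into orbits under these flips. By (\ref{flip}), the modulus of the sum over an orbit is the total $\nu$-weight of the orbit times
\[
\prod_{x\in\F}\ \prod_{c:\,\kappa_{M_c}(x)=1}\frac{|1+Y_xq^{a(c,x)}|}{1+Y_x},\qquad
a(c,x)=\sum_{d>c}\kappa_{M_d}(x)-\sum_{d<c}\kappa_{M_d}(x).
\]
All factors are at most $1$. The partial sums of $(\kappa_{M_c}(x))_c$ go from $0$ to $D_x$ by integer steps at most $1$. So for each $0\leq j<D_x$ some color $c$ steps from $j$ to $j+1$, and then $a(c,x)=D_x-1-2j$. Moreover, for $|s|\leq1$,
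\[
\log\frac{|1+Ye^{i\pi s}|}{1+Y}\leq-\frac{2Y\sin^2(\pi s/2)}{(1+Y)^2}\leq-\frac{2Ys^2}{(1+Y)^2}.
\]
Hence
\[
\log S\leq N\log Z(G,\nu)-\sum_{x\in\F}\frac{2Y_x}{(1+Y_x)^2}\sum_{j=0}^{D_x-1}\Bigl(\frac{D_x-1-2j}{N+1}\Bigr)^2.
\]
The inner sum is $N\kappa_p(x)^3/3+o(N)$. Comparing with (\ref{Slow}) proves (\ref{strong}).

{\em Toroidal case.} Let $\beta$ be the right side of (\ref{strong}). Lift $G$ to the plane, and cut out a parallelogram $P$ made of $n\times n$ fundamental domains in general position. Edges meeting $\partial P$ are stopped at their first intersection with it, which leaves $O(n)$ half-edges. Glue $P$ to its mirror image with colors exchanged, joining corresponding half-edges into edges of weight $1$. This gives a planar bipartite graph, on which $p$ induces a fractional matching. Its partition function is $\sum_HZ_H^2$, where $H$ is the set of half-edges used and $Z_H$ is the partition function of the remaining vertices of $P$. By the planar case, some $H$ satisfies $\log Z_H\geq n^2\beta-O(n)$.

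Choose Kasteleyn signs on $G$, with product $(-1)^{k+1}$ around each face of degree $2k$, and lift them. By Kasteleyn's theorem \cite{Kas}, two matchings have the same sign in the determinant of the signed weighted adjacency matrix if each cycle of their union encloses an even number of vertices. This holds for the matchings counted by $Z_H$, since no half-edge starts inside a cycle. Thus $Z_H=|\det K_H|$, where $K_H$ is the corresponding matrix.

Padded with zeros, $K_H$ differs in $O(n)$ entries from the matrix $K_n$ of the $n\times n$ cover of $G$. The Fourier transform splits $K_n$ into blocks $K(z_1,z_2)$ with $z_1^n=z_2^n=1$, obtained by multiplying the weights of $G$ by phases. For fixed $\delta>0$, eigenvalue interlacing gives
\[
2\log Z_H\leq\log\det(K_nK_n^*+\delta)+O(n)
\leq n^2\max_{|z_1|=|z_2|=1}\log\det\bigl(K(z_1,z_2)K(z_1,z_2)^*+\delta\bigr)+O(n).
\]
Letting $n\to\infty$ and then $\delta\to0$, we get $e^\beta\leq\max|\det K(z_1,z_2)|\leq Z(G,\nu)$.
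\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $p=\theta/\pi$. Theorem \ref{T1} applied to $G_n$ shows that the limit is at least $\Phi^*(G_1,\nu)\geq\Phi(p)$.

Suppose that it equals $\Phi(p)$. Then $p$ is an interior maximum of $\Phi$, and Lagrange's equations say that $\nu$ is gauge equivalent to $2\sin\theta$. No face has $\kappa_p>0$: otherwise Proposition \ref{curv}, applied to a positive density of disjoint translates of this face in $G_n$, would give a strict inequality. By Euler's formula, $\kappa_p$ sums to zero over $G_1$, so $\kappa_p\equiv0$. Now glue unit rhombi with half-angles $\theta_e$ according to $G_1$. The total angle is $2\pi$ at each vertex, and $2\pi(1-\kappa_p(x))=2\pi$ at the center of each face $x$. The result is a flat torus, whose universal cover is the required embedding.

The converse follows from (\ref{old}) and gauge invariance.
\end{proof}

\section{Proof of Theorem \ref{T3}}

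In this section $G\in\G_\eta$, $\nu$ is the critical weight function, and constants may depend on $\eta$. Vertex degrees are bounded and at least $3$. For a finite induced subgraph $A$, define the {\bf gap}
\[
\Gamma(A)=\log Z(A,\nu)-\Phi^*(A,\nu).
\]
It is gauge invariant, and non-negative by Theorem \ref{T1}. Since $\Phi(M)=\log\nu(M)$, it is at most the logarithm of the number of perfect matchings, so $\Gamma(A)=O(|A|)$.

For a matching $M$ and a square $Q$, let $A(Q,M)$ be the graph induced by the endpoints of the edges of $M$ contained in $Q$. Let $Q_R$ be the square of side $R$ centered at the origin, and $A_R=A(Q_R,M)$.

Section \ref{S31} introduces fractional matchings $p_u$ indexed by the open unit disc $\DD$. Sections \ref{S32} and \ref{S33} show that $\Gamma(A_R)=o(R^2)$ when $M$ is close to some $p_u$ at large scales. Section \ref{S34} shows that a stationary $M$ is either of this kind or rigid. Section \ref{S35} reduces the theorem to the stationary case.

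\subsection{Flat fractional matchings}\label{S31}

The following objects are standard, see \cite{Ken,GK,BCdT}. Let the rhombus of $e=wb$ have vertices $w,x,b,y$ in counterclockwise order, $w$ being white. Put $a_e=x-w$ and $a'_e=y-w$. Let $I_e=[a_e,a_e')$ be the counterclockwise arc of the unit circle, of length $2\theta_e$.

Around any vertex, the arcs $I_e$ follow each other counterclockwise and partition the circle. Around a face of degree $2k$ they also fit end to end, with total length $2\pi(k-1)$. Therefore, for $|\zeta|=1$,
\[
M_\zeta=\{e:\zeta\in I_e\}
\]
is a perfect matching of zero curvature. By Lemma \ref{euler}, {\em it has no alternating cycle}. For $u\in\DD$, let $p_u(e)$ be the harmonic measure of $I_e$ seen from $u$. The fractional matching $p_u$ is the Poisson integral of $\zeta\mapsto M_\zeta$, and $p_0=\theta/\pi$.

For vertices $v,v'$, Kenyon's function $f_{vv'}(z)$ is a product along any path of rhombus sides from $v$ to $v'$. A step with unit vector $a$ contributes $(z-a)^{-1}$ if it leaves a white vertex or enters a black one, and $z+a$ otherwise. The product does not depend on the path. For $e=wb$, set
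\[
K_z(w,b)=(a'_e-a_e)f_{wb}(z)=\frac1{z-a_e'}-\frac1{z-a_e},\qquad\nu_z(e)=|K_z(w,b)|,
\]
and set $K_z(w,b)=0$ for non-adjacent vertices. Up to diagonal factors, $K_z$ is the Dirac operator of \cite{Ken}. So it is a Kasteleyn matrix, and $\nu_z$ is gauge equivalent to $\nu$. Applying an automorphism of $\DD$ which sends $u$ to $0$, we find
\begin{equation}\label{sine}
2\sin\pi p_u(e)=(1-|u|^2)\,\nu_u(e).
\end{equation}

The difference of two fractional matchings $p,p'$ has a {\bf height function} $h_{p-p'}$ on faces, defined up to a constant. It increases by $(p-p')(e)$ when $e$ is crossed with its white end on the left. The next lemma is a truncation argument as in \cite{CKP}.

\begin{lem}\label{trunc}
Let $M$ be a perfect matching of $G$ with $h_{M-p_u}(x)=o(|x|)$. Then $A_R$ has a fractional matching equal to $p_u$ on all but $o(R^2)$ edges.
\end{lem}
\begin{proof}
We have $p_u\geq\delta$ for some $\delta>0$. A function is of the form $h_{p-p_u}$ if and only if its increment across each edge $e$ is at least $-p_u(e)$. This property is preserved by maxima and minima. It holds for $\pm\psi$, where $\psi=\frac\delta2\operatorname{dist}(\cdot,Q_{R'})$. Hence $\max(-\psi,\min(h_{M-p_u},\psi))$ defines a fractional matching $p$. It equals $p_u$ well inside $Q_{R'}$. For a suitable $R'=R-o(R)$, it equals $M$ near $\partial Q_R$, and so it restricts to $A_R$.
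\end{proof}

\subsection{Inverse Dirac operator}\label{S32}

For $z\in\DD$, $w$ white and $b$ black, define
\[
C_z(b,w)=\frac1{2\pi i\,f_{wb}(z)}\int_{1/\bar z}^{z}f_{wb}(\sigma)\,d\sigma,
\]
along a path crossing the unit circle once, in the direction of $w-b$. Then $K_zC_z=\mathrm{Id}$. For $z=0$ this is the identity of \cite[Theorem 4.2]{Ken}, whose proof does not use periodicity. Changing $z$ adds pieces of path which are the same for all $b$, and these contribute nothing because the rows of $K_\sigma$ sum to zero. For an edge $e=wb$, integrating $d\log\frac{\sigma-a'_e}{\sigma-a_e}$ along a path avoiding $I_e$ gives
\begin{equation}\label{edge}
K_z(w,b)\,C_z(b,w)=p_z(e).
\end{equation}

\begin{lem}\label{decay}
For $r<1$, one has $C_z(b,w)=O(1/|b-w|)$, uniformly in $|z|\leq r$.
\end{lem}
\begin{proof}
We first show, following an idea of \cite{BMS}, that $w$ is joined to $b$ by a path of rhombus sides whose steps all make an angle at most $\pi/2-\eta/2$ with one direction $\xi$.

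At each vertex of the rhombus tiling, every direction is within $\pi/2-\eta$ of some side. Take directions $\xi_j$ going once around the circle with spacing at most $\eta/2$, and infinite paths $\gamma_j$ from $w$ with steps within $\pi/2-\eta$ of $\xi_j$. Both $\gamma_j$ and $\gamma_{j+1}$ are monotone in the direction $\xi_j$. The closed regions between consecutive paths cover the plane, since interpolating linearly between these paths gives a family of curves from $w$ to infinity making one full turn. If $b$ lies between $\gamma_j$ and $\gamma_{j+1}$, a path from $b$ with steps within $\pi/2-\eta$ of $-\xi_j$ must meet one of them at a vertex. This gives the required path, with $\xi=\xi_j$.

Let it have $2n\geq|b-w|$ steps. Then $f_{wb}$ has $n+1$ poles in the half circle centered at $\xi$, and $n-1$ zeros in the opposite half circle, all at distance bounded below from $\pm i\xi$. The latter half circle contains the direction of $w-b$, so the contour may cross it anywhere.

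Map $\DD$ to the upper half-plane, sending $-\xi$ to $1$ and $\{\pm i\xi\}$ to $\{0,\infty\}$. Up to a constant, $f_{wb}$ becomes the product of two pole factors and of $n-1$ factors $(\tau-c)/(\tau+a)$, with $a,c$ in a fixed compact subset of $(0,\infty)$. The image $\rho e^{i\varphi_0}$ of $z$ lies in a fixed compact subset of the half-plane. Integrate along $\tau=\rho e^{i\varphi}$, $0\leq\varphi\leq\varphi_0$. On this arc the two pole factors are bounded above and below, and
\[
\frac{d}{d\varphi}\log\Bigl|\frac{\tau-c}{\tau+a}\Bigr|
=\Bigl(\frac{\rho c}{|\tau-c|^2}+\frac{\rho a}{|\tau+a|^2}\Bigr)\sin\varphi\geq c_0\sin\varphi
\]
for a constant $c_0>0$. So $|f_{wb}(\sigma)/f_{wb}(z)|=O\bigl(e^{-c_0(n-1)(\cos\varphi-\cos\varphi_0)}\bigr)$, whose integral is $O(1/n)$. Outside the disc use the reflected path, noting that $|f_{wb}(\sigma)\,d\sigma|$ is invariant under $\sigma\mapsto1/\bar\sigma$.
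\end{proof}

\subsection{Partition function of a square}\label{S33}

As in \cite{Ken,dT}, we differentiate a determinant along a deformation towards a degenerate model. Working with a rectangular matrix avoids any control of the inverse near the boundary.

\begin{prop}\label{square}
Let $M$ be a perfect matching of $G$ with $h_{M-p_u}(x)=o(|x|)$ for some $u\in\DD$. Then $\Gamma(A_R)=o(R^2)$.
\end{prop}
\begin{proof}
Let $W$ be the set of white vertices of $A_R$, and $B$ the set of all their neighbors in $G$, so that $|B|-|W|=O(R)$. Restrict $K_z$ to $W\times B$ and $C_z$ to $B\times W$. We still have $K_zC_z=\mathrm{Id}$. With sums over the edges incident to $W$, define
\[
D(z)=\tfrac12\log\det(K_zK_z^*),\qquad
\Phi_z=\sum_e\Bigl(p_z(e)\log\nu_z(e)+\frac1\pi L(\pi p_z(e))\Bigr).
\]
Perfect matchings of $A_R$ extend by $M$ to $G$, so their alternating cycles enclose an even number of vertices. Thus $Z(A_R,\nu_u)$ is the modulus of a maximal minor of $K_u$, and $\log Z(A_R,\nu_u)\leq D(u)$ by the Cauchy--Binet formula. By Lemma \ref{trunc}, $\Phi^*(A_R,\nu_u)\geq\Phi_u-o(R^2)$. It remains to prove
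\begin{equation}\label{goal}
D(u)-\Phi_u\leq o(R^2).
\end{equation}

Fix $r$ with $|u|<r<1$, and move $z$ at unit speed in $\{|z|\leq r\}$. Let $\Pi$ be the orthogonal projection on $\ker K_z$, which has rank $O(R)$. Since $K_z^*(K_zK_z^*)^{-1}=(\mathrm{Id}-\Pi)C_z$,
\[
\dot D=\operatorname{Re}\tr(C_z\dot K_z)-\operatorname{Re}\tr(\Pi C_z\dot K_z).
\]
By (\ref{edge}), the first term is $\sum_ep_z(e)\dot\nu_z(e)/\nu_z(e)$. This equals $\dot\Phi_z$, because by (\ref{sine}) the rest of $\dot\Phi_z$ is $-\log(1-|z|^2)\sum_e\dot p_z(e)=0$. The second term is at most $\|\Pi\|_{HS}\|C_z\|_{HS}\|\dot K_z\|$ in modulus, which is $O(\sqrt R\cdot R\sqrt{\log R})$ by Lemma \ref{decay}. Hence $D(z)-\Phi_z$ varies by $o(R^2)$ on $\{|z|\leq r\}$.

We now estimate it near the unit circle. By Cauchy--Binet, $D(z)\leq\log\widetilde Z(z)$, where $\widetilde Z(z)$ is the total $\nu_z$-weight of the matchings of all of $W$ into $B$. Let $|\zeta|=1$, with $\zeta$ not an endpoint of an arc $I_e$, and restrict $M_\zeta$ to $W$. The map $a\mapsto1/(\zeta-a)$ sends the circle minus $\zeta$ monotonically onto a line. So at each white vertex, the $\nu_\zeta$-weight of the edge of $M_\zeta$ is the sum of the weights of the other edges.

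A matching counted by $\widetilde Z$ differs from $M_\zeta$ along no cycle, and along at most $|B|-|W|$ alternating paths. Each path starts at a black vertex covered by $M_\zeta$ and ends at an uncovered one. By the previous paragraph, the weight ratio of such a path is its probability under a Markov chain, so the ratios of the paths with a given start sum to at most $1$. Therefore
\[
\widetilde Z(\zeta)\leq\nu_\zeta(M_\zeta)\,(|W|+1)^{|B|-|W|}.
\]
It follows that $D(r\zeta)-\Phi_{r\zeta}$ is at most $O(R\log R)$ plus the sum over $e$ of
\[
\Bigl|\log\frac{\nu_{r\zeta}(e)}{\nu_\zeta(e)}\Bigr|+M_\zeta(e)\log\nu_\zeta(e)-p_{r\zeta}(e)\log\nu_{r\zeta}(e)-\frac1\pi L(\pi p_{r\zeta}(e)).
\]
As $r\to1$, we have $\log\nu_{r\zeta}(e)\to\log\nu_\zeta(e)$ and $p_{r\zeta}(e)\to M_\zeta(e)$ in $L^2(|d\zeta|)$, uniformly in $e$. So the mean over $\zeta$ of this expression is at most some $\delta(r)$ tending to $0$. Averaging over $\zeta$ gives $D(u)-\Phi_u\leq O(\delta(r)R^2)+o(R^2)$, where the first constant does not depend on $r$. This proves (\ref{goal}).
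\end{proof}

\subsection{Stationary dimer configurations}\label{S34}

\begin{prop}\label{stat}
Let $(G,M)$ be a random graph of $\G_\eta$ with a perfect matching, whose law is invariant under all translations of the plane. Then almost surely $\Gamma(A_R)=o(R^2)$.
\end{prop}
\begin{proof}
By ergodic decomposition, we may assume that the law is ergodic. We shall use that a stationary set of vertices of zero density is almost surely empty.

{\em Step 1: slopes.} Let $p$ be a fractional matching which is a translation equivariant function of $(G,M)$. Extend $h_{p-p_0}$ to the plane by giving each vertex the mean of the values of the adjacent faces, and interpolating linearly on half-rhombi. Its gradient is bounded and stationary. Call the expected gradient the {\em slope} $s(p)$. By the ergodic theorem and the Arzel\`a--Ascoli theorem, almost surely
\[
h_{p-p_0}(x)=\langle s(p),x\rangle+o(|x|).
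\]
The slope is affine in $p$, and $s(p_0)=0$. The map $u\mapsto s(p_u)$ is the Poisson integral of $\zeta\mapsto s(M_\zeta)$. The latter is continuous at every $\zeta$ which is almost surely different from all the $a_e$, hence outside a countable set.

{\em Step 2: the polygon of slopes.} Choose continuity points $\zeta_0,\dots,\zeta_l=\zeta_0$ in counterclockwise order, cutting the circle into arcs of length less than $2\eta$. Write $M_j=M_{\zeta_j}$ and $s_j=s(M_j)$, with indices modulo $l$. From $M_{j-1}$ to $M_j$, the matched edge at a vertex either stays the same or moves to the next edge counterclockwise. Let $S_j$ be the set of vertices where it moves.

The symmetric difference of $M_{j-1}$ and $M_j$ consists of disjoint bi-infinite zig-zag paths covering $S_j$, which we call $j$-paths. Orient them so that edges of $M_j$ go from white to black. Then the edges attached to the left of a $j$-path are the other edges at its white vertices, and those attached to the right are the other edges at its black vertices.

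The {\em defect} of $p$ at $v\in S_j$ is the $p$-mass of the edges at $v$ which are not on the $j$-path. Following the faces on the left of a $j$-path, $h_{p-M_j}$ varies monotonically, by the sum of the defects at the white vertices passed. The function $h_{M_j-M_{j-1}}$ jumps by one across $j$-paths and is constant elsewhere. Summing over the pieces of $j$-paths in $Q_R$, the total defect at white vertices is therefore
\[
\pm\oint_{\partial Q_R}h_{p-M_j}\,dh_{M_j-M_{j-1}}+O(R),
\]
where the integral is a sum along a dual loop following $\partial Q_R$. Both heights have bounded increments and are asymptotically linear. So the defect per unit area is $\lambda_j(s(p))$, where
\[
\lambda_j(s)=\pm\det(s_j-s_{j-1},\,s-s_j),
\]
and the sign does not depend on $j$. The same holds for black vertices, using the right side. Thus $\lambda_j(s(p))\geq0$. In case of equality, $p$ has no defect anywhere on $S_j$, and we say that $p$ is {\em $j$-tight}.

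Call $j$ {\em active} if $S_j$ has positive density. If $j$ is not active, then $M_\zeta=M_j$ on the whole arc $[\zeta_{j-1},\zeta_j]$. Active indices exist, and satisfy $\lambda_j(0)>0$, because $p_0>0$ and degrees are at least $3$. Let
\[
\NN=\{s:\lambda_j(s)\geq0\text{ for all active }j\}.
\]
This convex set contains all slopes, and has $0$ in its interior. For active $j$, the segment $[s_{j-1},s_j]$ lies on $\partial\NN$. Since $\lambda_j(0)>0$, all these segments turn around $0$ in the same direction. Hence $\NN$ is a compact polygon, and the closed line $s_0s_1\cdots s_l$ runs monotonically around $\partial\NN$, at least once.

{\em Step 3: $s(M)$ is interior to $\NN$.} For $\zeta\in[\zeta_{j-1},\zeta_j]$, the slope $s(M_\zeta)$ lies on the line $\{\lambda_j=0\}$ if $j$ is active, and equals $s_j$ otherwise. The $\zeta_j$ are continuity points. So, for $r$ close to $1$, the map $\zeta\mapsto s(p_{r\zeta})$ sends this arc into a small neighborhood of that line or point, and sends $\zeta_j$ close to $s_j$. This loop is thus homotopic to $s_0s_1\cdots s_l$ in the complement of $s(M)$, and has non-zero winding number around $s(M)$. Consequently $s(p_u)=s(M)$ for some $u\in\DD$, and Proposition \ref{square} applies.

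{\em Step 4: $s(M)$ is on $\partial\NN$.} It lies on a full side $[s_a,s_b]$ of $\NN$, traced by the steps $a<j\leq b$. We choose $a$ active, so that $[s_{a-1},s_a]$ lies on the preceding side. Let $J$ be the set of active indices in $(a,b]$. The matchings $M$ and $M_a,\dots,M_b$ are $j$-tight for all $j\in J$.

The sets $S_j$, $j\in J$, are disjoint. Indeed, at a common vertex the matchings $M_a,\dots,M_b$ would use three different edges, contradicting tightness. Let $S$ be their union. Outside $S$ we have $M_a=M_b$.

Let $M'$ and $M''$ agree with $M$ outside $S$, and with $M_a$ and $M_b$ respectively on $S$. These perfect matchings are $j$-tight for $j\in J$, so their slopes lie in $[s_a,s_b]$. Since $M''-M'=M_b-M_a$, the slopes differ by $s_b-s_a$. This forces $s(M')=s_a$, so $M'$ is also $a$-tight.

Suppose that $M'\neq M_a$. Their symmetric difference contains a bi-infinite path, which avoids $S$. Both matchings being $a$-tight, this path either avoids $S_a$ or is an $a$-path. In both cases $h_{M_b-M_a}$ and $h_{M_a-M_{a-1}}$ are constant on the faces along its left side. But their slopes $s_b-s_a$ and $s_a-s_{a-1}$ are linearly independent, so their joint level sets are bounded. This is a contradiction.

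Hence $M$ is obtained from $M_a$ by switching matched and unmatched edges along some disjoint zig-zag paths. A zig-zag path meets the boundary of a face in pairs of consecutive edges, so this does not change the curvature. Thus $\kappa_M\equiv0$. By Lemma \ref{euler}, $A_R$ has only one perfect matching, and $\Gamma(A_R)=0$.
\end{proof}

\subsection{Proof}\label{S35}

\begin{proof}[Proof of Theorem \ref{T3}]
The lower bound is Theorem \ref{T1}. If the upper bound fails for some $\varepsilon$, there are graphs $G^n\in\G_\eta$ and subgraphs $A^n$ with $\Gamma(A^n)>\varepsilon|A^n|+n|\partial A^n|$. Since $\Gamma(A^n)=O(|A^n|)$, we have $|\partial A^n|=o(|A^n|)$.

Let $M^n$ be a random perfect matching of $A^n$, with probability proportional to its weight. Tile the plane by translates $Q$ of $Q_R$, and let $X$ be the set of edges of $M^n$ joining different squares. The probability of a given value of $X$ is $\nu(X)\prod_QZ(A(Q,M^n),\nu)/Z(A^n,\nu)$. Writing $H(X)$ for the entropy of $X$, we get
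\[
\log Z(A^n,\nu)=H(X)+\mathbb E\Bigl[\log\nu(X)+\sum_Q\log Z(A(Q,M^n),\nu)\Bigr].
\]
Fractional matchings of the graphs $A(Q,M^n)$ combine with $X$ into one of $A^n$, so that $\Phi^*(A^n,\nu)\geq\log\nu(X)+\sum_Q\Phi^*(A(Q,M^n),\nu)$. Subtract, and average over translations of the tiling. On average $O(|A^n|/R)$ edges of $A^n$ join different squares, and therefore
\begin{equation}\label{cut}
\Gamma(A^n)\leq O(|A^n|/R)+\mathbb E\int_{\mathbb C}R^{-2}\,\Gamma(A(y+Q_R,M^n))\,d^2y.
\end{equation}

Let $\Omega_n$ be the set of points within distance $2$ of a vertex of $A^n$. Its area is comparable to $|A^n|$. For fixed $R$, the points outside $\Omega_n$ contribute $O(|\partial A^n|)$ to the integral. Consider the law of $(G^n-y,M^n-y)$, with $y$ uniform in $\Omega_n$. Graphs of $\G_\eta$ with a matching form a compact metrizable space for convergence on bounded sets, so these laws converge along a subsequence. Since $|\partial A^n|=o(|A^n|)$, the limit is translation invariant and its matching is almost surely perfect.

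For $R\geq1$, the function $R^{-2}\Gamma(A_R)$ is bounded uniformly in $R$. It is continuous at configurations with no vertex on $\partial Q_R$, which have probability one in the limit. Thus (\ref{cut}) yields
\[
\varepsilon\leq C_1/R+C_1\,\mathbb E\bigl[R^{-2}\Gamma(A_R)\bigr]
\]
for the limit law, with $C_1$ independent of $R$. By Proposition \ref{stat} and dominated convergence, the right side tends to $0$ as $R\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
The function $\sum_{i=1}^dL(t_i)$ is strictly concave on $\{t_i>0,\ \sum t_i=\pi\}$ for $d\geq3$. For $d=3$ this is the concavity of the volume of an ideal tetrahedron \cite{Riv}. In general it is the sum over $1\leq j\leq d-2$ of this volume for the angles $t_1+\dots+t_j$, $t_{j+1}$ and $t_{j+2}+\dots+t_d$.

Consider the part of $\Phi$ coming from the edges at a white vertex of $A_n$ not in $\partial A_n$. It has a critical point at $p=\theta/\pi$, which is therefore its unique maximum. By compactness, it falls short of the maximum by at least some $c(\delta)>0$ when $p$ is at distance at least $\delta$ from $\theta/\pi$ on these edges. Hence $\Phi(p_n)\leq\Psi(A_n)+O(|\partial A_n|)$ for any fractional matchings $p_n$. Moreover $\Phi(p_n)=\Psi(A_n)+o(|A_n|)$ if and only if $\sum_e|p_n(e)-\theta_e/\pi|=o(|A_n|)$. With Theorem \ref{T3}, this gives the first item and the equivalence in the second.

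To construct an exhaustion, fix $\zeta$. The integer part of $h_{p_0-M_\zeta}$ is of the form $h_{M-M_\zeta}$ for a perfect matching $M$, and $h_{M-p_0}$ is bounded. By Lemma \ref{trunc}, the graphs $A(Q_n,M)$ have the required fractional matchings.

In the third item, the lower bound is Theorem \ref{T1} with $p=\theta/\pi$. For the upper bound, cut the torus along a reduced basis of its lattice. This cuts $o(|T_n|)$ edges. For each of the $e^{o(|T_n|)}$ ways of using these edges, apply the first item to the remaining planar graph.
\end{proof}

\end{document}
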